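# Ill-posedness of the modified Benjamin–Ono equation below $H^{1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $s<1/2$ the solution map of the real-valued equation $u_t+\mathcal Hu_{xx}=u^2u_x$ has no continuous extension to $H^s(\mathbb R)$, even with values in distributions. The data at which continuity fails are dense, and weak solutions with these data are not unique. This disproves a conjecture of Z. Guo and shows that $s\ge 1/2$ is the exact range of well-posedness.

**Contents.** 1. Introduction. 2. Notation and Definitions. 3. A Stability Estimate. 4. Approximate Solutions. 5. A Quintic Resonance. 6. Proof of Theorem 1.1.

## 1. Introduction

We consider the Cauchy problem for the modified Benjamin–Ono (mBO) equation
$$u_t+\mathcal Hu_{xx}=u^2u_x,\qquad u(x,0)=\phi(x),\tag{1.1}$$
where $x\in\mathbb R$, $u$ is real-valued, and $\mathcal Hu(x)=\frac1\pi\,\mathrm{p.v.}\int\frac{u(y)}{x-y}\,dy$. The scaling $u\mapsto\lambda^{1/2}u(\lambda x,\lambda^2t)$ makes $L^2$ the critical space. Smooth solutions conserve
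$$\int u^2\,dx\qquad\text{and}\qquad\int\Big(\frac12u\mathcal Hu_x-\frac1{12}u^4\Big)dx.\tag{1.2}$$

Local well-posedness in $H^s$ was proved by Kenig and Koenig [10] for $s\ge1$, by Molinet and Ribaud [15] for $s>1/2$, and by Kenig and Takaoka [12] for $s\geq1/2$. In [12] the existence time depends only on $\|\phi\|_{H^{1/2}}$. Below $H^{1/2}$ the solution map is not $C^3$ [16], which rules out a fixed-point argument but does not rule out continuity.

Guo [5] proved well-posedness for complex data in $H^s$, $s\geq 1/2$, with small $L^2$ norm. He also proved that for $s>1/4$ real $H^\infty$ solutions satisfy
$$\sup_{0\le t\le T}\|u(t)\|_{H^s}\le C\|\phi\|_{H^s},\tag{1.3}$$
where $T$ and $C$ depend only on $s$ and on a bound for $\|\phi\|_{H^s}$. See [17] for the periodic case. On this basis he proposed the following.

**Conjecture** ([5]). *For $s>1/4$ the solution map of (1.1) on real $H^\infty$ data extends continuously from $H^s$ to $C([-T,T]:H^s)$, with $T=T(\|\phi\|_{H^s})>0$.*

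The analogous statement for the integrable derivative Schrödinger equation is true down to $L^2$ [6]. For (1.1), the whole range $0\le s<1/2$ is listed as open in [2]. We show that continuity fails throughout this range.

**Theorem 1.1.** *Let $s<1/2$. There is a set of real data $\phi\in\bigcap_{r<1/2}H^r$, dense in $H^s$, with the following property. There exist $T_0>0$ and real solutions $u_m^\pm\in C([0,T_0]:H^\infty)$ of (1.1), with data $\phi_m^\pm$, such that:*

*(a) $\phi_m^\pm\to\phi$ in $H^r$ for every $r<1/2$, and $\phi_m^+-\phi_m^-\to0$ in $H^r$ for every $r\in\mathbb R$.*

*(b) For every $T\in(0,T_0]$ there is $\varphi\in C_c^\infty(\mathbb R)$ with*
$$\liminf_{m\to\infty}\ \sup_{0\le t\le T}\Big|\int(u_m^+-u_m^-)(x,t)\,\varphi(x)\,dx\Big|>0.$$

Together with [12], this shows that **(1.1) is locally well-posed in $H^s$ if and only if $s\ge1/2$**. In particular the Conjecture fails for every $s\in(1/4,1/2)$, also for arbitrarily small data. Combining the theorem with (1.3) gives non-uniqueness.

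**Corollary 1.2.** *Let $1/4<s<1/2$. For a dense set of real $\phi\in H^s$, problem (1.1) has two weakly continuous distributional solutions in $L^\infty([0,T]:H^s)$, for some $T>0$, which agree on no interval $[0,T']$. Both are limits of smooth solutions.*

**Remark 1.3.** Equation (1.1) is exactly the equation of the Conjecture. It is called defocusing in [5], but the quartic term in (1.2) is negative, so it is the focusing equation studied in [14]. Our proof uses this sign. The substitution $u\mapsto iu$ reverses the sign, so the range $s\geq1/2$ in the complex-valued theorem of [5] is optimal for both signs. For *real* solutions with nonlinearity $-u^2u_x$ we do not settle the question.

We now describe the proof. A wave train of frequency about $4N$ and amplitude $N^{\delta-1/2}$ is small in $H^s$ if $s\leq 1/2-3\delta$. It nevertheless has a modulational instability [1] with growth rate $N^{2\delta}$, so it quickly amplifies a perturbation that is smaller by any fixed power of $N$. We then let it collide with two trains of frequencies $N$ and $3N$. Because of the resonance
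$$1+1+4=3+3,\qquad 1^2+1^2+4^2=3^2+3^2,$$
the collision leaves behind a low-frequency wave of size $N^{-4.6}$. We can prescribe its shape, and its sign is that of the original perturbation. This wave serves as the perturbation of another train of much lower frequency. The times needed are summable, so a sign chosen at arbitrarily high frequency reaches a fixed frequency in a short time.

Once a train has been used, we lose control of it. However, it lies far to the right, and linear waves travel to the right. We show that its effect on the remaining trains is essentially $N^{-4.9}$, which is smaller than the signal.

The idea that errors can descend through infinitely many scales in finite time is due to Lorenz [13]; see [3] for an inverse cascade producing non-uniqueness in fluids. We use multiphase geometric optics (cf. [8]) and high-order approximate solutions in the spirit of Grenier [4]. The weighted estimate in Section 3 follows Kato [9] and Kenig and Martel [11]. The norm $H^{-1/2}$ was used for the linearized Benjamin–Ono equation in [7].

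Section 2 fixes notation and Section 3 proves the stability estimate. Sections 4 and 5 construct one step of the cascade. Section 6 proves Theorem 1.1 and Corollary 1.2.

## 2. Notation and Definitions

We write $\|\cdot\|$ for the $L^2(\mathbb R)$ norm, $D=-i\partial_x$, and
$$\mathcal A=\mathcal H\partial_x^2=\partial_x|D|,\qquad\mathcal R(V)=V_t+\mathcal AV-\tfrac13\partial_x(V^3).$$
Fix an even $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. The letters $C,c$ denote positive absolute constants. We fix an absolute constant $K$ which is much larger than all of them; they do not depend on $K$.

We use two classes of real $H^\infty$ functions:
$$\mathcal B_N=\{f:\operatorname{supp}\hat f\subset[-N^2,N^2],\ \|\langle x\rangle f\|\le N^2\},$$
$$\mathcal O_N=\{h:\operatorname{supp}h\subset[N^{0.99},\infty),\ \|h\|\le N^{-0.49},\ \|\hat h\|_{L^2(-1,1)}\le N^{-10}\}.$$

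For real $W$, let $[W]$ be the best constant in
$$\Big|\int Wy\,\partial_x\langle D\rangle^{-1}y\,dx\Big|\le[W]\,\|y\|_{H^{-1/2}}^2,\qquad y\text{ real}.$$
This seminorm bounds the growth rate in $H^{-1/2}$ for $y_t+\mathcal Ay=\partial_x(Wy)$.

**Lemma 2.1.** *We have $[W]\lesssim\|\langle\xi\rangle\hat W\|_{L^1}$. Moreover, for $\xi_0\ge1$,*
$$[\,2\operatorname{Re}(\Psi e^{2i\xi_0x})\,]\le\xi_0\|\Psi\|_{L^\infty}+C\xi_0^{1/2}\|\Psi\|_{H^2}.$$

**Proof.** Put $g=\langle D\rangle^{-1/2}y$, and let $g_+$ be its positive frequency part. As a quadratic form in $g$, the integral has the symbol
$$\frac i2\Big(\frac\xi{\langle\xi\rangle}+\frac\eta{\langle\eta\rangle}\Big)\langle\xi\rangle^{1/2}\langle\eta\rangle^{1/2}=i\operatorname{sgn}(\xi)\,1_{\xi\eta>0}\sqrt{\xi\eta}+O(\langle\xi+\eta\rangle^{1/2}).$$
This gives the first bound. It also shows that the integral equals
$$-2\operatorname{Im}\int W(|D|^{1/2}g_+)^2\,dx+O\big(\|\langle\xi\rangle^{1/2}\hat W\|_{L^1}\|g\|^2\big).$$
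By the first bound we may assume $\operatorname{supp}\hat\Psi\subset[-\xi_0,\xi_0]$. For $\xi,\eta>0$ write
$$\sqrt{\xi\eta}=\xi_0\,q(\xi)q(\eta)\,e^{(\xi+\eta-2\xi_0)/(2\xi_0)},\qquad q(\xi)^2=(\xi/\xi_0)e^{1-\xi/\xi_0}\le1.$$
Then the main term is at most $2\xi_0\|e^{D/(2\xi_0)}\Psi\|_{L^\infty}\|g_+\|^2$. Finally, $2\|g_+\|^2=\|g\|^2$ and $\xi_0\|e^{D/(2\xi_0)}\Psi-\Psi\|_{L^\infty}\lesssim\|\Psi\|_{H^2}$. ∎

## 3. A Stability Estimate

In the following proposition, the factor $\Gamma$ does not multiply the norm of the wave $h$ on the right.

**Proposition 3.1.** *Let $N$ be large, $M\ge N^K$ and $0<T\le1$. Let $V\in C^1([0,T]:H^\infty)$ be real, with*
$$\|\langle x\rangle V\|_{H^4}\le N^7,\qquad\|\mathcal R(V)\|\le M^{-10},\qquad\exp\int_0^T[V^2]\,dt\le\Gamma.\tag{3.1}$$
*Let $h\in\mathcal O_M$, and let $g\in H^\infty$ be real with $\|g\|\le\eta$, where $M^{-4.9}\le\eta\le N^{-K/4}\Gamma^{-1}$. Then the solution of (1.1) with $u(0)=V(0)+h+g$ exists on $[0,T]$, and*
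$$\|u(t)-V(t)\|\le N^C(\Gamma\eta+M^{-0.49}).$$

The operator $\mathcal A$ is convolution with the finite part of $G(x)=\frac2\pi x^{-3}$. Put $\mu=M^{-0.98}$ and split $\mathcal A=\mathcal A_0+\mathcal A_1$, where $\mathcal A_0$ has kernel $G_0=G\zeta(\mu x)$. The symbol of $\mathcal A_0$ is $O(\xi^2+\mu|\xi|)$, with derivative $O(\langle\xi\rangle)$. By scaling,
$$\|\partial_x^\alpha\mathcal A_1f\|\lesssim\mu^{2+\alpha}\|f\|,\qquad\|\partial_x^\alpha\mathcal A_1f\|_{L^\infty}\lesssim\mu^{3+\alpha}\sup_{|J|=1/\mu}\|f\|_{L^1(J)}\lesssim\mu^{5/2+\alpha}\|f\|,\tag{3.2}$$
where $J$ ranges over intervals.

Let $\psi_0=2-\arctan x$, and let $\psi$ be either $\psi_0/(1+e^{\mu x})$ or $\psi_0(x)+\psi_0(x-x_0)$. Then $-\psi'\gtrsim\langle x\rangle^{-2}\psi$ and $|\psi^{(\alpha)}|\lesssim\psi$. Also $\psi'(x)\sim\psi'(y)$ for $|x-y|\le1$, and $\psi(x)\sim\psi(y)$ for $|x-y|\le2/\mu$. For real $z$ set
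$$E=\int\psi z^2dx,\qquad\mathcal D=\iint_{|x-y|\le1}|\psi'(x)|\frac{|z(x)-z(y)|^2}{|x-y|^2}\,dx\,dy.$$
Summing the Gagliardo–Nirenberg inequality over unit intervals gives
$$\int|\psi'|z^4dx\lesssim\|z\|^2(\mathcal D+E).\tag{3.3}$$

**Lemma 3.2.** *Suppose $z_t+\mathcal A_0z=\frac13\partial_x((W+z)^3-W^3)+r$, with $|W|+|W_x|\le N^8\langle x\rangle^{-1}$ and $\|z\|\le N^{-9}$. Then*
$$E'+c\mathcal D\le CE+CN^{16}\int\langle x\rangle^{-2}\psi z^2dx+2\int\psi zr\,dx.$$

**Proof.** Symmetrizing gives
$$-2\int\psi z\,\mathcal A_0z=\frac12\iint(\psi(x)-\psi(y))G_0(x-y)(z(x)-z(y))^2+\int z^2\mathcal A_0\psi.$$
To justify this, truncate the kernel near zero; the counterterm is a multiple of $\partial_x$, for which the identity holds without the double integral. Since $\psi$ decreases and $|\mathcal A_0\psi|\lesssim\psi$, the right side is at most $-2c\mathcal D+CE$. The nonlinearity contributes
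$$\int\big(\psi(W^2)_x-\psi'W^2\big)z^2+\int\big(\tfrac23\psi W_x-\tfrac43\psi'W\big)z^3-\frac12\int\psi'z^4.$$
This is at most $CE+CN^{16}\int(\langle x\rangle^{-2}\psi z^2+|\psi'|z^4)$. The last term is absorbed by (3.3). ∎

**Proof of Proposition 3.1.** Put $w=u-V$. By a continuity argument we may assume $\|w\|\le N^{-K/8}$. The inequality $\|w\|_{L^4}^4\lesssim\|w\|^2\|w\|_{H^{1/2}}^2$ and (1.2) then bound $\|u\|_{H^{1/2}}$. Hence $u$ can be continued, by [12]. Define
$$F=\mathcal A_1w,\qquad\tau=-\zeta(x/M^{2.4})\int_0^tF\,dt',\qquad z=w-\tau,\qquad W=V+\tau.$$
By (3.2), $|\tau|+|\tau_x|\lesssim\langle x\rangle^{-1}$ and $\|\tau\|_{H^2}\lesssim\mu^2$. In particular $[W^2]\le[V^2]+1$. Lemma 3.2 applies to $z$, with
$$r=-\mathcal R(V)-\mathcal A_0\tau+\tfrac13\partial_x(W^3-V^3)-(1-\zeta(x/M^{2.4}))F.$$
Below, $E$ and $\mathcal D$ refer to $z$ and to $\psi=\psi_0/(1+e^{\mu x})$.

*Step 1: an energy with the sharp growth rate.* Let $L=N^{48}$, $\chi=\zeta(x/L)$, $y=\chi z$ and $Q=\|y\|_{H^{-1/2}}^2$. Interpolation between $H^{1/2}$ and $H^{-1/2}$ gives
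$$\|\zeta(x/N^8)z\|^2\lesssim N^8(\mathcal D+E)^{1/2}Q^{1/2}.$$
So Lemma 3.2 yields
$$E'+\tfrac c2\mathcal D\le CE+CLQ+2E^{1/2}\|\psi^{1/2}r\|.\tag{3.4}$$
Next,
$$y_t+\mathcal A_0y=\partial_x(W^2y)+[\mathcal A_0,\chi]z-\chi'W^2z+\chi\partial_x(Wz^2+z^3/3)+\chi r.$$
We pair this with $\langle D\rangle^{-1}y$. The first term on the right gives at most $[W^2]Q$.

The commutator has norm $O(1/L)$ from $L^2$ to $H^{-1}$. It involves only the values of $z$ on $|x|\le4/\mu$, where $\psi\sim1$. So the second and third terms give $O(E/L)$.

With $J=[-2L,2L]$, the fourth term gives at most
$$C\|y\|_{L^4}\|Wz^2+z^3/3\|_{L^{4/3}(J)}\lesssim N^8E^{1/2}\|z\|_{L^4(J)}^2+\|z\|_{L^4(J)}^4\lesssim E/L+N^C\|z\|^2(\mathcal D+E),$$
by (3.3). Adding $L^{-1}$ times (3.4) absorbs the term with $\mathcal D$. Thus $\mathcal E=Q+E/L$ satisfies
$$\mathcal E'\le2([V^2]+C)\mathcal E+C\mathcal E^{1/2}\|\psi^{1/2}r\|.\tag{3.5}$$
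Also $\mathcal E(0)\lesssim\eta^2$, because $\psi\lesssim\exp(-M^{0.01})$ on the support of $h$.

*Step 2: mass and local smoothing.* Taking suprema over $[0,t]$, set
$$m=M^{-0.49}+\sup\|w\|,\qquad\Xi=\sup\max_{\alpha\le2}\mu^{-\alpha}\|\partial_x^\alpha F\|_{L^\infty},\qquad Y=\eta+\Xi+\sup\mathcal E^{1/2}.$$
Splitting at $x=1/\mu$ gives
$$\|\langle x\rangle^{-1}w\|\lesssim E^{1/2}+\Xi+\mu m.\tag{3.6}$$
Apply Lemma 3.2 to $w$, with $V$ in place of $W$, remainder $-\mathcal R(V)-F$, and weight $\psi_0(x)+\psi_0(x-x_0)$. Gronwall's inequality, (3.6) and (3.3) give, uniformly in $x_0$,
$$m\lesssim M^{-0.49}+N^CY,\qquad\int_0^t\!\!\int_{x_0}^{x_0+1}w^4\,dx\,dt'\le N^Cm^4.\tag{3.7}$$
By Cauchy–Schwarz, $\int_0^t\int_J|w|^3\le N^C\mu^{-1/2}m^3$ whenever $|J|=1/\mu$.

*Step 3: the far field.* We have
$$F_t=-\mathcal A_1\mathcal Aw-\mathcal A_1\mathcal R(V)+\tfrac13\mathcal A_1\partial_x(u^3-V^3),\qquad|u^3-V^3|\lesssim V^2|w|+|w|^3.$$
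The symbol of $\mathcal A_1$ decays rapidly in $\xi/\mu$. Hence $\mathcal A_1h$ contributes at most $M^{-9}$ to $\Xi$, and $\|\partial_x^\alpha\mathcal A_1\mathcal Aw\|_{L^\infty}\lesssim\mu^{9/2+\alpha}m$. Integrating in time and using (3.2),
$$\Xi\lesssim M^{-9}+\mu^2\eta+\mu^{9/2}m+N^C\mu^{7/2}m^3+N^C\mu^4\sup\|\langle x\rangle^{-1}w\|.$$
Now $\mu^{9/2}M^{-0.49}=\mu^{7/2}M^{-1.47}=M^{-4.9}$ and $m\le1$. So (3.6) and (3.7) imply
$$\Xi\le N^C(M^{-4.9}+\mu^2Y).\tag{3.8}$$

*Step 4: conclusion.* We have $\|\mathcal A_0\tau\|\lesssim\mu^2M^{1.2}\Xi\le\Xi$ and $\|\partial_x(W^3-V^3)\|\le N^C\Xi$. On $x\ge M^{2.4}$ the weight $\psi$ is exponentially small. On $x\le-M^{2.4}$ we split $w$ into its parts on $x>0$ and $x<0$, and get
$$\|F\|_{L^2(x\le-M^{2.4})}\lesssim M^{-4.8}m+\mu^2(E^{1/2}+M^{1.2}\Xi).$$
Thus $\|\psi^{1/2}r\|\le N^C(M^{-4.9}+\mu^2Y)$. Since $N^C\mu^2\ll1$, (3.5), (3.8) and Gronwall's inequality give $Y\le N^C\Gamma\eta$. Now (3.7) gives the stated bound, which improves the continuity assumption. ∎

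## 4. Approximate Solutions

Let $0<\delta\le(100K)^{-1}$ and $R\ge K$. Set
$$\kappa=N^\delta,\quad\rho=\kappa^{1/K},\quad n=\rho^{1/K},\quad M=N^R,\quad\lambda=\kappa^2,\quad T=\frac{4.6\log M}{\lambda},\quad T_1=\kappa^{-K}.$$

**Proposition 4.1.** *Let $N\ge N_*(\delta,R)$ and $B,f\in\mathcal B_n$. There are $\tilde B,\tilde f\in\mathcal B_N$ and smooth real functions $V^\pm$ on $\mathbb R\times[-T,T_1]$ such that:*

*(a) $\|\tilde B-B\|_{H^{1/2-3\delta}}\le\kappa^{-1/2}$ and $N^{-1}\le\|\tilde f'\|\le1$.*

*(b) $\|V^\pm(-T)-\tilde B\mp M^{-4.6}\tilde f'\|\le M^{-10}$.*

*(c) $V^\pm$ satisfy (3.1) on $[-T,T_1]$, with $\Gamma=2M^{4.6}$.*

*(d) $V^\pm(T_1)=B\pm N^{-4.6}f'+h^\pm+g^\pm$, where $h^\pm\in\mathcal O_N$ and $\|g^\pm\|\le\frac12n^{-K/3}N^{-4.6}$.*

We prove (a)–(c) here and (d) in Section 5. In these two sections implicit constants may depend on $\delta$, $R$ and the number of derivatives, but not on $N,B,f$. Exponents $C$ remain absolute. We assume $\log M\le n$, and put
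$$\varepsilon=\kappa^2N^{-1/2},\qquad\sigma=\kappa^{-1}N^{-1/10}.$$

For a positive function $m(t)$, we write $a\prec m$ if for all $\alpha,\beta\geq0$
$$\|\langle x/N\rangle\partial_x^\alpha\partial_t^\beta a(t)\|\lesssim\rho^\alpha(N\rho)^\beta m(t).$$
If $a\prec m$ and $a'\prec m'$, then $aa'\prec\rho mm'$ and $\mathcal Aa\prec\rho^2m$. If $a\prec 1$, the part of $a$ with frequencies $|\xi|\ge\kappa/2$ is $O(N^{-\infty})$.

Let $b$ solve (1.1) with $b(T_1)=B$. The time interval is much shorter than $n^{-C}$. The usual energy estimates for $b$ and $xb$, with $[\mathcal A,x]=2|D|$, give
$$\|\langle x\rangle\partial_x^\alpha\partial_t^\beta b\|\lesssim n^{C(1+\alpha+\beta)}\quad\text{on }[-T,T_1].\tag{4.1}$$
In particular $b\prec\rho$.

### Phases and resonances

Let $\nu=(\nu_1,\nu_3,\nu_4,l)\in\mathbb Z^4$, with unit vectors $e_1,e_3,e_4,e_0$. Define
$$j=\nu_1+3\nu_3+4\nu_4,\qquad p=\nu_1+9\nu_3+16\nu_4,\qquad k=l-\nu_4,\qquad|\nu|=|\nu_1|+|\nu_3|+|\nu_4|,$$
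$$\xi_\nu=jN+k\kappa,\qquad\Theta_\nu=\xi_\nu x-(pN^2+8kN\kappa)t.$$
We seek
$$V^\pm=\sum_\nu(\pm1)^l\,a_\nu(x,t)\,e^{i\Theta_\nu},\qquad a_{-\nu}=\overline{a_\nu}.\tag{4.2}$$
The indices will range over a finite set independent of $N$. Write $(a^3)_\nu$ for the triple convolution in $\nu$. The amplitude equations are
$$\mathcal P(a)_\nu:=L_\nu a_\nu-\tfrac13(i\xi_\nu+\partial_x)(a^3)_\nu=0,$$
where
$$L_\nu=\begin{cases}\partial_t+2|\xi_\nu|\partial_x-i\operatorname{sgn}(\xi_\nu)\partial_x^2+i\Omega_\nu,&\xi_\nu\ne0,\\ \partial_t+\mathcal A+i\Omega_\nu,&\xi_\nu=0,\end{cases}$$
$$\Omega_\nu=(j|j|-p)N^2+(2|j|-8)kN\kappa+O(\kappa^2).$$
Precisely, $\Omega_\nu=\xi_\nu|\xi_\nu|+\partial_t\Theta_\nu$. Since $\xi_\nu\neq0$ implies $|\xi_\nu|\ge\kappa$, amplitudes $a_\nu\prec\rho$ satisfy
$$\mathcal R(V^\pm)=\sum(\pm1)^l\,\mathcal P(a)_\nu e^{i\Theta_\nu}+O_{L^2}(N^{-\infty}).\tag{4.3}$$

There are three kinds of indices.

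* $\nu$ is *static* if $j=p=k=0$. Equivalently, $\nu\in\mathbb Z\nu^*$, where $\nu^*=(2,-2,1,1)$.
* $\nu$ is *travelling* if $j\ne0$, $p=j|j|$, and either $k=0$ or $|j|=4$.
* Otherwise $\nu$ is *nonresonant*, and $|\Omega_\nu|\gtrsim N\kappa$.

We call the travelling indices $\pm e_1$, $\pm e_3$ and $\pm e_4+le_0$ *principal*.

If four real numbers satisfy $\sum\xi_i=\sum\xi_i|\xi_i|=0$, then they form two opposite pairs. Indeed, if there are at most two of each sign, this follows by comparing sums and sums of squares; three of one sign are impossible. Consequently,
$$p=j|j|\ \text{ and }\ |\nu|\le3\quad\Longrightarrow\quad|\nu|\le1.\tag{4.4}$$

### The leading term

For integers $r\geq1$ let $y_r=x-2rNt$, and let $\Phi_r$ solve
$$(\partial_t+2rN\partial_x)\Phi_r=rNb^2,\qquad\Phi_r(-T)=0.$$
By (4.1), $|\partial_x^\alpha\Phi_r|\lesssim n^{C(1+\alpha)}$. So multiplication by $e^{\pm i\Phi_r}$ preserves the relation $\prec$.

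Put $\Phi(x)=\frac12\int_{-\infty}^xB^2$, and fix a real $\varphi_0\in C_c^\infty(-1,1)$ with $\|\varphi_0\|=1$. Since $|f|\lesssim n^3$, we can define
$$\alpha_1(y)=\rho^{1/2}\varphi_0(\rho y),\qquad\alpha_3(-2x)=\sqrt8\,e^{i\Phi(x)/2}\zeta(x/\rho)(n^4+f(x))^{1/2}.\tag{4.5}$$
Let $\chi=\zeta(y_4/(20\rho))$. The nonzero amplitudes of the leading family $a^0$ are $a_0^0=b$, the following ones, and their conjugates:
$$\begin{aligned}a^0_{e_r}&=A_r=N^{-1/2}e^{i\Phi_r}\alpha_r(y_r)\qquad(r=1,3),\\ a^0_{e_4}&=A_4=\tfrac12\kappa N^{-1/2}\chi\,e^{i\Phi_4+i\lambda t(\chi^2-1)},\\ a^0_{e_4+e_0}&=A_+=\tfrac12\kappa\sigma N^{-1/2}\zeta(y_4/(10\rho))\,e^{i\Phi_4+(1+2i)\lambda t},\\ a^0_{e_4-e_0}&=A_-=\tfrac i2\kappa\sigma N^{-1/2}\zeta(y_4/(10\rho))\,e^{i\Phi_4+(1-2i)\lambda t}.\end{aligned}$$
Note that
$$(\partial_t+8N\partial_x+i\lambda)A_4=4iN(b^2+|A_4|^2)A_4.$$

Define a model $\mathcal L$ for the linearization of $\mathcal P$ as follows. It acts as $i\Omega_\nu$ on nonresonant indices, as $\partial_t$ on static indices, and as $\partial_t+2|j|N\partial_x-ijNb^2$ on travelling indices. For $\nu=e_4+le_0$ we add
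$$i(l-1)^2\lambda a_\nu-4iN\big(2|A_4|^2a_\nu+A_4^2\,\overline{a_{e_4-le_0}}\big),$$
and for $-\nu$ we add the conjugate expression. We invert $\mathcal L$ with zero data at $t=-T$, except that for $\nu=0$ we take zero data at $t=T_1$.

The substitution $a_{e_4+le_0}=e^{i\Phi_4+i\lambda t(\chi^2-1)}c_l$ turns $\mathcal La=0$, for fixed $y_4$, into
$$\dot c_l=-i\lambda(l^2-2l)c_l+i\lambda\chi^2(c_l+\overline{c_{-l}}).$$
The pair $A_\pm$ solves this system. For $l\ne0$ the propagator has norm at most $e^{\lambda(t-t')}$, and for $l=0$ at most $1+2\lambda(t-t')$. Each derivative of the propagator in $y_4$ costs $O(\lambda T/\rho)=O(1)$.

### Supports and sizes

Our families will have the following properties. There is $\ell\lesssim\rho$ such that, with $t_0=\ell/N$ and the tubes $\mathcal T_r=\{|y_r|\le\ell\}$:

* **(S1)** If $\xi_\nu\ne0$, then $a_\nu$ is supported in a bounded number of tubes.
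* **(S2)** For $|t|>t_0$, a nonstatic $a_\nu$ vanishes unless $(j,p)\in\mathbb Z(r,r^2)$ for some $r\ge1$, with $k=0$ if $r\ne4$. In that case it is supported in $\mathcal T_r$ for these times.
* **(S3)** For $t<-t_0$, $a_\nu$ vanishes unless $\nu\in\mathbb Ze_1\cup\mathbb Ze_3\cup(\mathbb Ze_4+\mathbb Ze_0)$.

The family $a^0$ has these properties. They are preserved by $\mathcal P$, since the tubes are disjoint for $|t|>t_0$ and $L_\nu$ is local when $\xi_\nu\ne0$. They are preserved by $\mathcal L^{-1}$ after enlarging $\ell$, since a travelling index is transported along $\mathcal T_{|j|}$.

Call a product of amplitudes *transversal* if it vanishes for $|t|>t_0$, or if it contains both $b$ and an amplitude with $\xi_\nu\ne0$. By (4.1) and (S1), the bound for such a product has an extra factor $\rho^C\langle Nt\rangle^{-1}$.

Put $d(\nu)=|\nu|$ if $|\nu|\le5$. Otherwise let $d(\nu)\in\{4,5\}$ have the parity of $|\nu|$. The function $d$ is subadditive. Set
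$$\sigma_0=1,\qquad\sigma_{\pm1}=\sigma e^{\lambda t},\qquad\sigma_l=\sigma^{3/2}e^{\lambda t}\quad(|l|\ge2).$$
Then $\sigma_l\sigma_{l'}\lesssim\sigma^{1/2}\sigma_{l+l'}$ if $l,l'\ne0$. Define the weights
$$w_\nu=\begin{cases}\kappa^{-1/2}N^{-1/2},&\nu=\pm e_1,\pm e_3,\\ \kappa^{1/4}N^{-1/2},&\nu=\pm e_4,\\ \kappa^{1/2}N^{-1/2}\sigma_l,&\nu=\pm e_4+le_0,\ l\ne0,\\ \varepsilon^{d(\nu)+2}\sigma_l,&\text{otherwise.}\end{cases}$$

**Lemma 4.2.** *There is a family $a$ satisfying (S1)–(S3) such that $a_0(T_1)=B$, $a_\nu-a_\nu^0\prec w_\nu$ and $\mathcal P(a)_\nu\prec M^{-11}$.*

**Proof.** Set $a^{m+1}=a^m-\mathcal L^{-1}\mathcal P(a^m)$. We claim that
$$a^{m+1}-a^m\prec\kappa^{-m/8}w.$$
Since $\mathcal P(a^m)=\mathcal L(a^m-a^{m+1})$, the lemma then follows by taking $m$ large in terms of $\delta$ and $R$.

For $m=0$ we estimate $\mathcal L^{-1}\mathcal P(a^0)$. For the induction we estimate $\mathcal L^{-1}$ of
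$$\mathcal P(a^{m+1})=\mathcal P(a^{m+1})-\mathcal P(a^m)-\mathcal L(a^{m+1}-a^m).$$
Each term here has a factor $a^{m+1}-a^m$, which supplies $\kappa^{-m/8}$. We suppress this power and show that each term gains $\rho^C\kappa^{-1/4}\le\kappa^{-1/8}$ relative to $w$.

Consider first the parts of $L_\nu$ omitted from $\mathcal L$. After applying $\mathcal L^{-1}$, they have relative size $\rho/\kappa$, $\rho^2T$, $\rho^C\kappa T$ and $\rho^C\kappa^2T_1$ for nonresonant, static, principal and other travelling indices respectively. All these are at most $\rho^C/\kappa$. The same holds for the error from replacing $i\xi_\nu+\partial_x$ by $ijN$ in the terms kept in $\mathcal L$. These bounds also suffice for the principal amplitudes of $a^0$.

To estimate products, write $a_0=b+(a_0-b)$. Give $b$ *order* $0$ and each principal amplitude order $1$. Call all other amplitudes, including $a_0-b$, *secondary*, and give them order $d(\nu)+2$. A product in $(a^3)_\nu$ of total order $o$, with $\iota$ principal factors, is
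$$\prec\rho^C\kappa^{-\iota}\varepsilon^o\sigma_l.$$
The number $o-d(\nu)$ is even and at least twice the number of secondary factors.

Applying $\mathcal L^{-1}(i\xi_\nu+\partial_x)$ costs at most $\rho^C$ times the following factor.

| Index $\nu$ | Cost |
|---|---|
| nonresonant, with $p\ne j\lvert j\rvert$ or $j=0$ | $N^{-1}=\kappa^{-4}\varepsilon^2$ |
| other nonresonant, or static | $\kappa^{-1}$ |
| principal | $NT$ |
| other travelling | $NT_1$ |
| travelling, when the product is transversal | $1$ |

The fourth line uses (S3). In the third and fifth lines, the growth of the propagator for $l\ne0$ is matched by the factor $e^{\lambda t}$ in $\sigma_l$.

*Case 1: the first line of the table.* Here $o\ge d(\nu)$ suffices.

*Case 2: the second line.* We need $o\ge d(\nu)+2$. This holds if there is a secondary factor. Otherwise $|\nu|\le1$ by (4.4), and $o=d(\nu)$ would force the product to be $b^3$ or $b^2a_\nu$ with $\nu$ principal. The former is cancelled by the equation for $b$, and the latter does not belong to this case.

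*Case 3: $\nu$ is travelling but not principal.* By (4.4), $|\nu|\ge4$, so there is a secondary factor. If $o\ge d(\nu)+4$, we gain $N\varepsilon^2T_1=\kappa^{4-K}$.

Suppose $o=d(\nu)+2$, so that there is exactly one secondary factor $a_{\nu'}$. The product $b^2a_\nu$ is in $\mathcal L$. Any other product has a principal factor, and so gains $\kappa^{-1}$ if it is transversal.

If it were not transversal, it would have two principal factors from the same tube $\mathcal T_r$, with $r=|j|$, and $d(\nu')=d(\nu)-2\le3$. By (S2), modulo $\mathbb Ze_0$ we would have $\nu=\pm e_r+q\nu^*$ with $q\ne0$. Then $\nu'=m'e_r+q\nu^*$ modulo $\mathbb Ze_0$, with $m'$ odd. This gives $|\nu'|\ge4$, a contradiction.

*Case 4: $\nu$ is principal.* Products of order at least $5$, and transversal products of order $3$, contribute $\kappa^CN^{-3/2}\sigma_l$. The product $b^2a_\nu$ is in $\mathcal L$. It remains to treat three principal factors from one tube. In $\mathcal T_1$ and $\mathcal T_3$ these gain $\rho^CT$.

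In $\mathcal T_4$, the linearization at $A_4$ is in $\mathcal L$. So each remaining term contains, besides the difference, a factor $A_\pm$, $\overline{A_\pm}$ or a correction $a-a^0$. There are three possibilities.

* A correction with $l=0$ has size $\kappa^{-3/4}$ relative to $\kappa N^{-1/2}$.
* Two factors with $l\ne0$ gain $\sigma^{1/2}$.
* If the difference has $l=0$ and exactly one factor has $l\ne0$, the definition of $w$ gives a gain $\kappa^{-1/4}$.

In $\mathcal P(a^0)$, the terms in $\mathcal T_4$ of degree at most one in $A_\pm$ were solved for. The others gain $\sigma^{1/2}$. This proves the claim. ∎

**Proof of Proposition 4.1 (a)–(c).** Define $V^\pm$ by (4.2) and Lemma 4.2. Let $\Pi=\zeta(2D/N^2)$, and set
$$\tilde B=\tfrac12\Pi(V^++V^-)(-T),\qquad\tilde f=\tfrac12M^{4.6}\partial_x^{-1}(1-\zeta(D))\Pi(V^+-V^-)(-T).$$
The bounds on the amplitudes give $\tilde B,\tilde f\in\mathcal B_N$. By (S3), the indices with odd $l$ that are present at $t=-T$ have $\xi_\nu\ne0$. So the frequency cutoffs cause errors $O(N^{-\infty})$, which proves (b).

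Since $e^{-\lambda T}=M^{-4.6}$, the function $\tilde f'$ is dominated by the contributions of $A_\pm$ and their conjugates, which are almost orthogonal. Hence $\|\tilde f'\|\sim\rho^{1/2}N^{-3/5}$. Also
$$\|\tilde B-B\|_{H^{1/2-3\delta}}\lesssim n^CT+N^{1/2-3\delta}\varepsilon\lesssim\kappa^{-1}.$$
This proves (a).

The first two bounds in (3.1) follow from Lemma 4.2 and (4.3). For the third, expand $(V^\pm)^2$. Since $4N|A_4|^2\le\lambda$, Lemma 2.1 gives
$$[\,2\operatorname{Re}(A_4^2e^{2i\Theta_{e_4}})\,]\le\lambda+o(1).$$
Any other product of two amplitudes, of index $\nu$ and size $\prec m$, contributes at most $\rho^C\langle\xi_\nu\rangle m$, again by Lemma 2.1. Up to a factor $\rho^C$, the time integrals of these contributions are bounded as follows:

* $\varepsilon$ for transversal products;
* $T$ for products with $j=0$, and for two principal factors in $\mathcal T_1$ or in $\mathcal T_3$;
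* $N\varepsilon^3$ for products of order at least $3$;
* $\kappa^{-3/4}$ for the remaining products of two principal factors in $\mathcal T_4$.

Therefore $\int_{-T}^{T_1}[(V^\pm)^2]\,dt\le\lambda T+o(1)$, which proves (c). ∎

## 5. A Quintic Resonance

In this section we prove Proposition 4.1 (d). Let $h^\pm$ be the sum of the nonstatic terms of (4.2) at $t=T_1$. By (S2), it is supported in $x\ge NT_1\geq N^{0.99}$, and all its terms have $|\xi_\nu|\geq\kappa$. Since $\|h^\pm\|\lesssim\varepsilon$, we get $h^\pm\in\mathcal O_N$.

As $a_0(T_1)=B$, it remains to compute $a_{q\nu^*}(T_1)$ for $q\geq1$. Call a term *negligible* if it is $\prec\kappa^{-1/3}N^{-4.6}$. We omit the errors $\mathcal P(a)$, which are much smaller than this. Set
$$Z=A_1^2\,\overline{A_3}^{\,2}A_+,\qquad I(x)=\int Z(x,t)\,dt.$$
The function $Z$ vanishes for $|t|>t_0$, and $Z\prec\rho^CN^{-2.6}$.

**Lemma 5.1.** *For $q\ge2$, $a_{q\nu^*}(T_1)$ is negligible. There is a real absolute constant $\gamma$ such that, up to a negligible term,*
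$$2\operatorname{Re}a_{\nu^*}(T_1)=\frac1{2N}\partial_x\operatorname{Re}I+\frac\gamma N\partial_x\Big(B(x)\int_{-\infty}^xB\operatorname{Im}I\,dx'\Big).\tag{5.1}$$

**Proof.** By (S3), $a_{q\nu^*}$ vanishes for $t<-t_0$. It solves
$$\partial_ta_{q\nu^*}=-\mathcal Aa_{q\nu^*}+\tfrac13\partial_x(a^3)_{q\nu^*}.\tag{5.2}$$

*Step 1: reduction to two terms.* Consider a product in $(a^3)_{q\nu^*}$, of size $\prec m$, whose factors are not all static. It is either transversal or supported in the tubes. In the first case its time integral is $\prec\rho^Cm/N$. In the second case each $x$ lies in the tubes for a time $O(\rho/N)$. By Cauchy–Schwarz the integral is then $\prec\rho^C(T_1/N)^{1/2}m$.

Products of order at least $8$ therefore contribute $\kappa^CT_1^{1/2}N^{-4.6}$, which is negligible. A product of lower order has exactly one secondary factor $a_{\nu'}$. If $q$ is even, then $|\nu'|\geq8$, so the other two factors would both be $b$; such a product has only static factors. If $q$ is odd, there are two possibilities, both of order $7$:

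* **(I)** two principal factors and $|\nu'|=3$, which forces $q=1$;
* **(II)** the factor $b$, one principal factor, and $d(\nu')=4$.

Products of type (II) are transversal. Their integrals are $\prec\kappa^CN^{-9/2}\sigma_q$, which is negligible for $q\geq3$. We will see in Step 2 that products of type (I) are transversal up to negligible contributions.

So all these products together contribute $\prec\kappa^CN^{-4.6}$ to (5.2), at all times. The remaining terms of (5.2) are $\mathcal Aa_{q\nu^*}$ and products of static factors. They are bounded by $\rho^C$ times the size of the amplitudes $a_{q'\nu^*}$ with $q'\ne0$, and their time integrals gain a factor $T_1$.

Iterating (5.2) finitely many times gives $a_{q\nu^*}\prec\kappa^CN^{-4.6}$. Hence the remaining terms are negligible as well. This proves the first assertion and reduces the second to types (I) and (II), with $q=1$.

*Step 2: type (I).* If $|\nu|\in\{2,3\}$, then $p\ne j|j|$ by (4.4). The equation for $a_\nu$ gives
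$$a_\nu=\frac{c_\nu}{3N}(a^3)_\nu^{\mathrm{pr}}+\text{error},\qquad c_\nu=\frac j{j|j|-p},\qquad\text{error}\prec\kappa^C\varepsilon^{|\nu|+4}\sigma_l.\tag{5.3}$$
Here "pr" denotes the products with no secondary factor.

Insert (5.3) into the products of type (I). The error has total order $9$, so its contribution is negligible. The main term is a multiple of
$$Z'=a_{e_1}^2\,\overline{a_{e_3}}^{\,2}a_{e_4+e_0},$$
which is transversal. The five factors can be divided into the outer pair and the inner triple as follows.

| Values of $j$ in the pair | $(1,1)$ | $(1,4)$ | $(1,-3)$ | $(4,-3)$ | $(-3,-3)$ |
|---|---|---|---|---|---|
| $(j,p)$ of the triple | $(-2,-2)$ | $(-5,-17)$ | $(2,8)$ | $(-1,-7)$ | $(6,18)$ |
| $c_\nu$ | $1$ | $5/8$ | $-1/2$ | $-1/6$ | $1/3$ |
| Number of orderings | $3$ | $6$ | $12$ | $6$ | $3$ |

There are three positions for the secondary factor. So the sum of the products of type (I) is
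$$\frac1N\Big(3+\frac{15}4-6-1+1\Big)Z'=\frac3{4N}Z'.$$
By Lemma 4.2, $Z'-Z\prec\rho^C\kappa^{-1/2}N^{-2.6}$, and this difference is transversal. So we may replace $Z'$ by $Z$. By (5.2), we obtain the first term of (5.1).

*Step 3: type (II).* These products add up to $6b(\varrho_1+\varrho_3+\varrho_4)$, where
$$\varrho_r=\sum_{\nu\text{ principal},\ |j(\nu)|=r}a_\nu\,a_{\nu^*-\nu}.$$
Both factors are travelling, with opposite values of $j$. Hence the terms $ijNb^2$ cancel when we apply $\partial_t+2rN\partial_x$ to their product.

The other terms in the equation for $a_\nu$ are $\prec\kappa^C\varepsilon\sigma_l$. In the equation for $a_{\nu^*-\nu}$, the other terms are $\prec\kappa^C\varepsilon^6\sigma_{1-l}$, except for $\pm irN/3$ times the products of order exactly $6$. Each such product has one secondary factor, whose index has length $2$ or $3$. We substitute (5.3) for this factor. All coefficients in (5.3) are real, so we obtain
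$$(\partial_t+2rN\partial_x)\varrho_r=i\gamma_r\,bZ'+\text{error},\qquad\gamma_r\in\mathbb R,\qquad\text{error}\prec\kappa^C\varepsilon^7\sigma.$$
The error is supported in the tubes and in $t\ge-t_0$. It contributes $\kappa^CT_1\varepsilon^7\sigma$ to $\varrho_r$. Since $b\varrho_r$ is transversal, its contribution to $a_{\nu^*}(T_1)$ is negligible. Likewise we may replace $Z'$ by $Z$, and $b$ by $B$, using (4.1).

Let $\varrho_r^0$ solve the resulting transport equation, with source $i\gamma_rBZ$ and zero data at $t=-T$. Integrating in $t$ and then in $x$,
$$2rN\int_{-T}^{T_1}\varrho_r^0\,dt=\int_{-\infty}^x\big(i\gamma_rBI-\varrho_r^0(T_1)\big)\,dx'.$$
The term with $\varrho_r^0(T_1)$ is supported in $x\ge NT_1$. There $B$ gains a factor $n^C/(NT_1)$, so its contribution is negligible. Taking real parts gives the second term of (5.1). ∎

**Proof of Proposition 4.1 (d).** On the support of $Z$ we have $|x|\lesssim\rho$ and $|t|\le t_0$. There (4.1) gives $\Phi_r=\Phi(x)+O(\kappa^{-1})$, with the corresponding bounds for derivatives. The cutoff in $A_+$ equals one there, since $y_4=(3y_3-y_1)/2$.

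Substitute $y=y_1$, so that $y_3=3y-2x$. Then
$$I(x)=\tfrac14N^{-3.6}\Big(e^{i\Phi(x)}\int\alpha_1(y)^2\,\overline{\alpha_3(3y-2x)}^{\,2}dy+O_{H^1}(\rho^C/\kappa)\Big).$$
The function $\alpha_1^2$ is an approximate identity of width $1/\rho$, and $\|\alpha_3^2\|_{H^2}\le n^C\rho^{1/2}$. Therefore (4.5) gives
$$I=2N^{-3.6}\Big(\zeta(x/\rho)^2(n^4+f)+O_{H^1}(n^C\rho^{-1/2})\Big).$$
The main term is real, and
$$\big\|\partial_x\big(\zeta(x/\rho)^2(n^4+f)\big)-f'\big\|\le n^C\rho^{-1/2}.$$
By Lemma 5.1,
$$2\operatorname{Re}a_{\nu^*}(T_1)=N^{-4.6}\big(f'+O_{L^2}(n^C\rho^{-1/2})\big).$$
The index $\nu^*$ has $l=1$, so this term enters $V^\pm$ with the sign $\pm$. Since $\rho=n^K$, (d) follows. ∎

## 6. Proof of Theorem 1.1

Fix $s<1/2$ and a real function $B_0$ with $\hat B_0\in C_c^\infty$. Such functions are dense in $H^s$. Put $f_0=0$, and choose $0<\delta_1\le(100K)^{-1}$ with $s\le1/2-3\delta_1$. Let
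$$N_*(\delta)=\max\{N_*(\delta,K^2/\delta),\ N_*(\delta,2K^2/\delta)\}.$$
Take $N_0\ge N_*(\delta_1)$ so large that $B_0\in\mathcal B_{N_0}$. For $k\geq1$ define
$$N_k=N_{k-1}^{K^2/\delta_k},\qquad\delta_{k+1}=\begin{cases}\delta_k/2,&\text{if }N_k\ge N_*(\delta_k/2),\\ \delta_k,&\text{otherwise.}\end{cases}$$
Then $N_k\ge N_*(\delta_k)$ for all $k\geq1$, and $\delta_k\to0$.

Apply Proposition 4.1 successively, with
$$(\delta,n,N,M)=(\delta_k,N_{k-1},N_k,N_{k+1}),\qquad(B,f)=(B_{k-1},f_{k-1}).$$
Call the output $(B_k,f_k)$, and let $\tau_k=T+T_1$ be the duration of this step. Here $\kappa=N_{k-1}^{K^2}$ and $\tau_k\le\kappa^{-1}$, so $\sum\tau_k<\infty$.

By Proposition 4.1 (a), $B_k$ converges to some $\phi$ in $H^r$ for every $r<1/2$. Moreover, $\|\phi-B_0\|_{H^s}$ is arbitrarily small if $N_0$ is large. This gives the density.

Define
$$\mathcal U_k^\pm=\Big\{B_k\pm N_{k+1}^{-4.6}f_k'+h+g:\ h\in\mathcal O_{N_{k+1}},\ g\in H^\infty\text{ real},\ \|g\|\le N_k^{-K/3}N_{k+1}^{-4.6}\Big\}.$$
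We claim that, for $k\geq 1$, a solution starting in $\mathcal U_k^\pm$ exists for time $\tau_k$ and then lies in $\mathcal U_{k-1}^\pm$. By Proposition 4.1 (b) and (c), we can apply Proposition 3.1 with
$$\eta=2N_k^{-K/3}N_{k+1}^{-4.6},\qquad\Gamma=2N_{k+1}^{4.6}.$$
At the end of the step, the solution differs from $V^\pm(T_1)$ in $L^2$ by at most
$$N_k^C\big(4N_k^{-K/3}+N_{k+1}^{-0.49}\big)\le N_k^{-10}\le\tfrac12N_{k-1}^{-K/3}N_k^{-4.6}.$$
The claim now follows from Proposition 4.1 (d).

Set
$$\phi_m^\pm=B_m\pm N_{m+1}^{-4.6}f_m'\in\mathcal U_m^\pm.$$
For $r\geq0$ we have $\|f_m'\|_{H^r}\lesssim N_m^{2r}$, while $\log N_{m+1}/\log N_m\to\infty$. This proves part (a) of the theorem. By the claim, the solutions $u_m^\pm$ exist at least up to time $T_0=\tau_1$.

Given $T\in(0,T_0]$, choose $k\ge1$ with $\sum_{i>k}\tau_i\le T$. For each $m>k$, the claim gives $u_m^\pm(t_m)\in\mathcal U_k^\pm$ at the time $t_m=\sum_{i=k+1}^m\tau_i\le T$.

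Let $\varphi=\zeta(x/N_k^{10})f_k'$. Its support is disjoint from that of every $h\in\mathcal O_{N_{k+1}}$, and $\|\varphi-f_k'\|\lesssim N_k^{-6}$. Since $N_k^{-1}\le\|f_k'\|\le1$,
$$\int(u_m^+-u_m^-)(x,t_m)\,\varphi(x)\,dx\ge N_{k+1}^{-4.6}\big(\|f_k'\|^2-2N_k^{-K/3}\big)\ge\tfrac12N_{k+1}^{-4.6}N_k^{-2}.$$
The right side does not depend on $m$. This proves part (b). ∎

**Proof of Corollary 1.2.** By (1.3), the solutions $u_m^\pm$ are bounded in $L^\infty([0,T]:H^s)$ for some $T\in(0,T_0]$. Since $H^s\subset L^4$, the equation bounds $\partial_tu_m^\pm$ in $L^\infty([0,T]:H^{-2})$. Along a subsequence, $u_m^\pm$ therefore converge in $C([0,T]:L^3_{\mathrm{loc}})$, and weakly in $H^s$ uniformly in time. The limits are weakly continuous distributional solutions with datum $\phi$. By Theorem 1.1 (b), they differ somewhere on every interval $[0,T']$. ∎
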